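\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\ex}{ex}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}

\title[Modified Bootstrap Percolation in All Dimensions]{The Second and Third Terms for Modified Bootstrap Percolation in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In modified bootstrap percolation on $[n]^d$, a vertex becomes infected once it has an infected neighbor in each of the $d$ coordinate directions. Holroyd showed that the critical probability is asymptotic to $\lambda/\ell$, where $\lambda=\pi^2/6$ and $\ell$ is the $(d-1)$-times iterated logarithm of~$n$, and he asked for the second term. We prove that for all $d\geq2$,
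\[
p_c([n]^d)=\frac{\lambda}{\ell}-\frac{\sqrt\lambda}{\ell^{3/2}}\biggl(\frac{\sqrt{2+\sqrt2}}{2}\log\frac{\ell}{\lambda}+\nu+o(1)\biggr),
\]
where $\nu\approx3.4656$ is given in closed form. For $d=2$, the second term was conjectured by Hartarsky and Teixeira. We also show that the local version of the planar model has the same first two terms but a different third term. The difference is governed by the enumeration of separable permutations.
\end{abstract}

\maketitle

\section{Introduction}\label{se:intro}

Let $A\subseteq\Z^d$ be a set of initially infected vertices, or \emph{sites}. In \emph{modified bootstrap percolation}, we set $A_0=A$ and
\[
A_{t+1}=A_t\cup\bigl\{v : \text{$v$ has a neighbor in $A_t$ in each coordinate direction}\bigr\}.
\]
The \emph{closure} of $A$ is $[A]=\bigcup_t A_t$. A box $Q$ is \emph{internally filled} if $[A\cap Q]=Q$. We place each site in $A$ independently with probability~$p$, write $P_d(n)$ for the probability that $[n]^d$ is internally filled, and define the \emph{critical probability}
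\[
p_c([n]^d)=\inf\{p:P_d(n)\geq1/2\}.
\]
When $d=2$ we also consider the \emph{infection time} $\tau=\min\{t:0\in A_t\}$.

This is a variant of the $r$-neighbor model of Chalupa, Leath, and Reich~\cite{CLR}, in which any $r$ infected neighbors suffice. The order of magnitude of the critical probability was found by Aizenman and Lebowitz~\cite{AL}, Cerf and Cirillo~\cite{CC}, and Cerf and Manzo~\cite{CM}. The modified model was the first for which a sharp threshold was proved in every dimension. This was done by Holroyd~\cite{Hol,HolD}. Let $\lambda=\pi^2/6$, and let $\log_{(k)}$ and $\exp_{(k)}$ denote $k$-fold iterates.

\begin{theorem}\label{thm:Hol}
For all $d\geq2$, we have $p_c([n]^d)=(\lambda+o(1))/\log_{(d-1)}(n)$.
\end{theorem}

Holroyd~\cite[Open Problem (iii)]{HolD} asked for the second term of this expansion. For the $2$-neighbor model in the plane, the corresponding question is well understood. Gravner and Holroyd~\cite{GH} improved the upper bound by summing over many disjoint ways for the infected set to grow, and Uzzell~\cite{Uzz} extended their bound to the $r$-neighbor model for all $d\geq r\geq2$. Lower bounds in the plane were proved by Gravner, Holroyd, and Morris~\cite{GHM} and by Hartarsky and Morris~\cite{HM}. Hartarsky and Teixeira~\cite{HT} then identified the constant in the second term, both for that model and for the Frob\"ose model.

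These lower bounds do not cover the modified model, and Hartarsky~\cite{Har} discovered that it behaves differently.

\begin{theorem}\label{thm:Har}
Let $d=2$. There exists $c>0$ such that with high probability as $p\to0$,
\[
\log\tau\leq\frac{\lambda}{p}-\frac{c\log(1/p)}{\sqrt p}.
\]
\end{theorem}

Hartarsky and Teixeira~\cite[Section 8.2]{HT} conjectured that the correct value of $c$ is $\kappa/2$, where
\[
\kappa=\sqrt{2+\sqrt2}.
\]
To our knowledge, no lower bound beyond Theorem~\ref{thm:Hol} has been proved in any dimension. We answer Holroyd's question, prove this conjecture, and determine one further term. Let
\begin{equation}\label{eq:nu}
\nu=\kappa\biggl(1+\frac{13}{4}\log2-\log\bigl(\kappa+\sqrt2\bigr)+\frac1{\sqrt2}\log\frac{1+\kappa}{(1+\sqrt2)^{3/2}}\biggr)\approx3.4656
\end{equation}
and
\begin{equation}\label{eq:Lambda}
\Lambda=\Lambda(p)=\frac{\lambda}{p}-\frac{\kappa\log(1/p)}{2\sqrt p}-\frac{\nu}{\sqrt p}.
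\end{equation}

\begin{theorem}\label{thm:main}
Let $d\geq2$ and $\ell=\log_{(d-1)}(n)$. As $n\to\infty$,
\begin{equation}\label{eq:main}
p_c([n]^d)=\frac{\lambda}{\ell}-\frac{\sqrt\lambda}{\ell^{3/2}}\biggl(\frac{\kappa}{2}\log\frac{\ell}{\lambda}+\nu+o(1)\biggr).
\end{equation}
Moreover, if $d=2$, then $\sqrt p\,(\log\tau-\Lambda)\to0$ in probability as $p\to0$.
\end{theorem}

Our second result concerns growth from a single seed. A rectangle $T\subseteq\Z^2$ is \emph{locally filled} if there are rectangles $R_0\subseteq\dots\subseteq R_l=T$ such that $R_0$ is a single site of $A$ and each $R_{i+1}$ equals $[R_i\cup\{v_i\}]$ for some $v_i\in A$. Define $P_2^{\loc}(n)$ and $p_c^{\loc}([n]^2)$ accordingly. This local model was studied in \cite{DLBD,GHloc,BM}. The main tool of~\cite{HT} is that, for the $2$-neighbor and Frob\"ose rules, restricting to local growth changes $\log\tau$ by at most a power of $\log(1/p)$. For the modified rule, Hartarsky and Teixeira predicted a discrepancy of order $p^{-1/2+o(1)}$ (see~\cite{HTnum}). We find it exactly.

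\begin{theorem}\label{thm:local}
The critical probability $p_c^{\loc}([n]^2)$ satisfies \eqref{eq:main} with $\ell=\log n$ and with $\nu$ replaced by
\[
\nu_{\loc}=\kappa\bigl(1+\log(4/\kappa)\bigr)\approx3.2748.
\]
Moreover, if $n=\lfloor4\log(1/p)/p\rfloor$, then as $p\to0$,
\[
\log\frac{P_2(n)}{P_2^{\loc}(n)}=\frac{2(\nu-\nu_{\loc})+o(1)}{\sqrt p}.
\]
\end{theorem}

We note that $2\nu_{\loc}\approx6.55$. The numerical estimate of this coefficient in~\cite{HTnum} is $6.54$.

The paper is arranged as follows. Section~\ref{se:outline} sketches the argument, and Section~\ref{se:notation} collects notation and preliminary facts. In Section~\ref{se:aux}, we state our key estimate, Theorem~\ref{thm:droplet}, and introduce an auxiliary growth process. The lower and upper bounds in that theorem are proved in Sections \ref{se:lower} and~\ref{se:upper}. We deduce Theorems \ref{thm:main} and~\ref{thm:local} in Section~\ref{se:proofs} and close with open questions in Section~\ref{se:open}.

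\section{Outline of the Proof of Theorem~\ref{thm:main}}\label{se:outline}

\subsection{Two Dimensions}

As in~\cite{AL}, the problem is to estimate the probability that a rectangle of size about $\log(1/p)/p$ is internally filled. An infected $a\times a$ square gains a row or column whenever that line contains an infected site, which happens with probability about $1-e^{-pa}$. Multiplying these probabilities gives $\exp(-2\lambda/p)$.

The idea that we take from \cite{GH} and~\cite{Uzz} is to allow \emph{detours}. One side of the rectangle is empty, the rectangle grows in another direction, and eventually an infected site at a corner releases the blocked side. A sequence of detours is less likely than steady growth. However, different sequences are disjoint events, and there are enough of them to outweigh the loss. Theorem~\ref{thm:Har} was also proved in this way.

To obtain exact constants, we must allow detours inside detours, with up to three sides blocked at once. The bookkeeping that we use for this is a version of the ``frame states'' of~\cite{HT}, which have precursors in~\cite{DLBD}. The effect is to increase the probability of gaining a line by about $\kappa\sqrt p\,e^{-pa/2}$. For $p^{-1/2}\ll a\ll p^{-1}$, this is a relative gain of $\kappa/(a\sqrt p)$, and summing over $a$ gives the second term.

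When $a$ is of order $p^{-1/2}$, a further kind of detour matters. A set of $k$ infected sites may fill a $k\times k$ square on its own, and this square may touch the rectangle at a corner. It then supplies $2k$ lines at a cost of $p^k$, which is comparable to the cost of $2k$ ordinary steps. Such sets are the separable permutation matrices, whose connection with bootstrap percolation was found by Shapiro and Stephens~\cite{SS}. They are not available to the local model, and they account for the gap between $\nu$ and $\nu_{\loc}$.

For the matching upper bound on the probability, we explore an internally filled rectangle from a well-chosen site, following the same detours whenever possible. If all four sides become blocked, then the rectangle must merge with another internally filled rectangle that is no larger than itself. We show by induction, with an explicit weight function, that such mergers are negligible.

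\subsection{Higher Dimensions}

The sites on a face of an infected cube follow the modified rule in one dimension fewer. Conversely, the $d$-dimensional process is dominated by independent $(d-1)$-dimensional processes in parallel slices. Holroyd~\cite{HolD}, building on \cite{CC,CM}, used these facts to prove Theorem~\ref{thm:Hol} by induction on~$d$. We follow his argument and check that it is precise enough to preserve all three terms.

\section{Notation and Preliminaries}\label{se:notation}

Throughout, $p$ is sufficiently small, and $c$ and $C$ denote positive constants that may depend on parameters declared to be fixed. We omit floor signs where they do not matter. Let
\[
q=-\log(1-p),\qquad L=\log(1/p),\qquad N=8L/p,\qquad \eta=L^{-2}.
\]
Until Section~\ref{se:proofs}, we work in $\Z^2$.

A set is \emph{occupied} if it meets $A$, and \emph{empty} otherwise. If a rectangle $R$ has $a$ columns and $b$ rows, we write $\dim R=(a,b)$ and $\phi(R)=a+b$, and we let $I(a,b)$ be the probability that $R$ is internally filled. Two rectangles \emph{touch} if their $\ell^\infty$-distance is at most~$1$. Three facts follow directly from the update rule. The closure of two touching rectangles is the smallest rectangle containing both. A union of pairwise non-touching rectangles is its own closure. Finally, if $[\Omega]$ is a rectangle, then each of its rows and columns meets~$\Omega$.

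Call a finite set \emph{assembled} if it is a single site, or if it is the disjoint union of two assembled sets whose closures touch. The following lemma is standard~\cite{AL,Hol}.

\begin{lemma}\label{le:rect}
The closure of a finite set is a union of pairwise non-touching rectangles, each of which is the closure of an assembled subset. If $T$ is internally filled, then there are internally filled rectangles $T_0\subseteq\dots\subseteq T_l=T$ such that $T_0$ is a single site and $T_{i+1}=[T_i\cup S_i]$, where $S_i$ is internally filled, touches $T_i$, and satisfies $\phi(S_i)\leq\phi(T_i)$.
\end{lemma}

\begin{proof}
Start with singletons and join two sets whenever their closures touch. For the second statement, undo these joins, always following the part whose closure has the larger value of~$\phi$.
\end{proof}

Since $\phi(T_{i+1})\leq2\phi(T_i)$, an internally filled rectangle with $\phi\geq N/2$ contains one with $N/2\leq\phi\leq N$.

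If $\Omega$ is assembled and $\dim[\Omega]=(a,b)$, its \emph{excess} is
\[
\ex(\Omega)=2|\Omega|-a-b\geq|a-b|.
\]
When two assembled sets are joined, the excess of the union is the sum of their excesses plus the number of rows and columns that meet both closures. So $\ex(\Omega)=0$ exactly when every join is corner to corner, that is, when $\Omega$ is a \emph{separable permutation matrix}. Such a matrix splits uniquely into indecomposable ones along either diagonal, and if it has at least two points, then it is decomposable along exactly one diagonal. Let $W_k$ count those of order $k$ that are indecomposable along a given diagonal. Then $W(y)=\sum_kW_ky^k$ satisfies $W=y+W^2/(1-W)$, so
\begin{equation}\label{eq:W}
W(y)=\frac{2y}{1+y+\sqrt{1-6y+y^2}}\qquad\text{for }0\leq y\leq y_c:=3-2\sqrt2.
\end{equation}

Let $z_c=y_c^{-1/2}=1+\sqrt2$, and for $z\geq z_c$ let $\Phi(z)=\kappa z\sqrt{W(z^{-2})}$. By~\eqref{eq:W}, $\Phi$ decreases from $\Phi(z_c)=z_c$ to $\kappa$, is H\"older continuous with exponent $1/2$, and satisfies $\Phi(z)=\kappa+O(z^{-2})$. For $x\geq0$, define $m(x)$ and $\beta(x)$ by
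\begin{equation}\label{eq:m}
m(x)=x+\Phi(m(x)),\qquad\beta(x)=m(x)-x.
\end{equation}
Then $m$ is increasing and $\beta$ is decreasing, so both are $1$-Lipschitz. Also, $\kappa\leq\beta<5/2$ and $\beta(x)=\kappa+O(x^{-2})$. The H\"older bound gives
\begin{equation}\label{eq:mgrowth}
m(x+x')-m(x)\geq c\min\{x',(x')^2\}\qquad\text{for }x,x'\geq0.
\end{equation}
Define $m_k$ in the same way, with $W$ truncated after its $k$th term. Each $m_k$ is increasing and $1$-Lipschitz, and $m_1(x)=x+\kappa$. By monotone convergence of the series, $m_k\uparrow m$ pointwise.

A line of $t$ sites is occupied with probability $\rho(t)=1-e^{-qt}$. For $n\geq0$, put
\[
\rho_n=\rho(n/2),\qquad e_n=e^{-qn/4},\qquad x_n=\rho_n/\sqrt p,
\]
so that $\rho_n=1-e_n^2$, and let
\begin{equation}\label{eq:mu}
\mu_n=\rho_n+\sqrt p\,\bigl(\beta(x_n)e_n+\eta\bigr),\qquad G(n)=\mu_1\cdots\mu_n.
\end{equation}
We think of $\mu_n$ as the probability of gaining one line when detours are allowed. The term $\eta$ leaves room for errors. For fixed $X\geq1$, let
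\[
\Sigma(X,n)=\sum_{l\leq n}\log\rho_l+\frac2{\sqrt p}\int_0^X\log\frac{m(x)}x\,dx+\sum_{2X/\sqrt p<l\leq n}\log\Bigl(1+\frac{\kappa\sqrt p\,e_l}{\rho_l}\Bigr).
\]

\begin{proposition}\label{prop:sums}
Uniformly for $N/2\leq n\leq N$,
\[
\lim_{X\to\infty}\limsup_{p\to0}\sqrt p\,\bigl|\Sigma(X,n)+2\Lambda\bigr|=0\qquad\text{and}\qquad\log G(n)=-2\Lambda+o(p^{-1/2}).
\]
If $m(x)$ is replaced by $x+\kappa$, the same holds with $\nu_{\loc}$ in place of~$\nu$.
\end{proposition}

The proof is a calculation, which we defer to the Appendix.

We also need a way to compare rectangles of different shapes. For $n=a+b$, we have
\begin{equation}\label{eq:Delta}
\Delta(a,b):=\rho_n^2-\rho(a)\rho(b)=\bigl(e^{-qa/2}-e^{-qb/2}\bigr)^2\leq\rho_n^2\,\frac{(a-b)^2}{n^2}.
\end{equation}
The inequality holds because $\sqrt\Delta/\rho_n=\sinh(q|a-b|/4)/\sinh(qn/4)$. Define
\[
B(a,b)=\frac{\rho_2\rho_3\cdots\rho_{n+1}}{\prod_{i\leq a}\rho(i)\prod_{i\leq b}\rho(i)},\qquad\text{so that}\qquad\frac{B(a+1,b)}{B(a,b)}=\frac{\rho_{n+2}}{\rho(a+1)}.
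\]

\begin{lemma}\label{le:B}
Let $n=a+b$. Then
\begin{enumerate}[(i)]
\item $B(a+1,b)\geq B(a,b)/(1+e_{n+1}^2)\geq B(a,b)/2$;
\item $B(a+1,b+1)\geq B(a,b)$;
\item $B(a,b)\leq n+1$ and $B(a,a)\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), use $\rho(a+1)\leq\rho(n+1)=\rho_{n+1}(1+e_{n+1}^2)$. For (ii), use $\rho(a+1)\rho(b+1)\leq\rho_{n+2}^2$. For (iii), note that for given $n$, the denominator of $B$ is smallest when $|a-b|\leq1$. In that case $B$ is the product of the ratios $\rho_{l+1}/\rho_l\in[1,1+1/l]$ over even $l\leq n$.
\end{proof}

\section{Growth in an Auxiliary Process}\label{se:aux}

Here is the estimate from which our main results will follow.

\begin{theorem}\label{thm:droplet}
As $p\to0$, the following hold uniformly.
\begin{enumerate}[(i)]
\item If $a\geq N/3$, then $\log I(a,a)\geq-2\Lambda-o(p^{-1/2})$.
\item If $N/2\leq a+b\leq N$, then $\log I(a,b)\leq-2\Lambda+o(p^{-1/2})$.
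\item $\sum_{a+b\leq N}(a+b)^4I(a,b)\to0$.
\end{enumerate}
The same statements hold for locally filled rectangles, with $\nu_{\loc}$ in place of~$\nu$.
\end{theorem}

Both bounds use the following description of detours. A \emph{side} of a rectangle $R$ is the segment of sites outside $R$ that are adjacent to one of its four edges. We number the sides cyclically by $\Z_4$, and \emph{corner} $i$ is the corner between sides $i$ and~$i+1$. Its \emph{corner site} is the site outside $R$ that is diagonally adjacent to it.

A \emph{block of order $k$} at a corner is a separable permutation matrix that occupies the $k\times k$ square meeting $R$ corner to corner there, and that is indecomposable along the diagonal through that corner. Thus no $l\times l$ subsquare at that corner with $1\leq l<k$ contains $l$ of its points. There are $W_k$ such blocks, and the only block of order $1$ is the corner site.

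A \emph{state} is a triple $(R,i,j)$ with $i\in\Z_4$ and $0\leq j\leq3$. Side $i$ is \emph{active}, and the $j$ sides $i-1,\dots,i-j$ are \emph{blocked}. A corner is \emph{open} if it lies between the active side and a blocked side, and \emph{sealed} if it lies between two blocked sides. The number of open corners is $o_j$, where $(o_0,o_1,o_2,o_3)=(0,1,1,2)$. There are three kinds of moves.
\begin{itemize}
\item A \emph{side move} advances the active side by one line and leaves $(i,j)$ unchanged.
\item A \emph{pause}, allowed when $j\leq2$, changes $(i,j)$ to $(i+1,j+1)$.
\item A \emph{corner move of order $k$} at an open corner advances both sides at that corner by $k$ lines, and \emph{releases} the one that was blocked. At corner $i-1$, it changes $(i,j)$ to $(i-1,j-1)$. At corner $i$, it changes $(i,3)$ to $(i,2)$.
\end{itemize}
A blocked side may get longer, but it stays blocked and does not advance until it is released. A sealed corner does not move while it remains sealed. A \emph{growth sequence from $R$ to $R'$} is a sequence of moves that starts from $R$ with $j=0$ and stops on first reaching~$R'$.

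The constant $\kappa$ enters through the numbers
\[
(v_0,v_1,v_2,v_3,v_4)=\bigl(1,\,1,\,1/\sqrt2,\,\sqrt2-1,\,0\bigr).
\]
Since $\kappa^{-2}=1-1/\sqrt2$, they satisfy
\begin{equation}\label{eq:eigen}
v_{j+1}+\kappa^{-2}o_jv_{j-1}=v_j\qquad(0\leq j\leq3),
\end{equation}
where the second term is absent for $j=0$.

\begin{lemma}\label{le:frozen}
Give weight $\sigma>0$ to side moves, $\theta>0$ to pauses, and $w_l>0$ to corner moves of order $l\leq k$, and weight a sequence by the product over its moves. Suppose that $z>\sigma$ and that $\delta=1-\sigma/z$ satisfies
\[
\delta^2=\kappa^2\theta\sum_{l\leq k}w_lz^{-2l}.
\]
Then for each integer $M\geq1$ there exist $s,t\geq0$ with $M\leq s+t\leq M+2k$ and the following property. For every $R$, there are an initial active side and a rectangle $R'$ with $\dim R'=\dim R+(s,t)$ such that the growth sequences from $R$ to $R'$ have total weight at least
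\[
v_3\min\{\delta/\theta,\theta/\delta\}^3(M+2k)^{-4}z^{s+t}.
\]
The same holds with $s$ and $t$ interchanged.
\end{lemma}

\begin{proof}
Let $\psi_j=v_j(\delta/\theta)^j$. Multiply the weight of a move that adds $u$ lines and changes $j$ to $j'$ by $z^{-u}\psi_{j'}/\psi_j$. By~\eqref{eq:eigen}, the new weights out of each state sum to~$1$. Run the resulting Markov chain until at least $M$ lines have been added. There are at most $(M+2k)^4$ possible final rectangles, so one of them has probability at least $(M+2k)^{-4}$. Converting back to the original weights gives the bound. The weights do not depend on $R$, and rotating the moves by a right angle interchanges $s$ and~$t$.
\end{proof}

\section{Proof of Theorem~\ref{thm:droplet}(i)}\label{se:lower}

For $R\subseteq R'$, let $D(R,R')$ be the event that $[R\cup(A\cap R')]=R'$. It depends only on the sites of $R'\setminus R$, so
\[
I(\dim R')\geq I(\dim R)\,\Prob(D(R,R')).
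\]
We grow a square in stages. Each stage uses Lemma~\ref{le:frozen} twice, first with $(s,t)$ and then with $(t,s)$, so that it ends with a square. We treat small and large squares separately.

\begin{lemma}\label{le:small}
Fix $k$ and $X$, let $1\leq a\leq X/\sqrt p$, and let $M=\lceil p^{-1/10}\rceil$. There exists $a'\in[a+M,a+M+2k]$ such that
\[
I(a',a')\geq p^C\bigl(\sqrt p\,m_k(a\sqrt p)\bigr)^{2(a'-a)}I(a,a).
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{le:frozen} with $\sigma=ap$, $\theta=1$, $w_l=W_lp^l$, and $z=\sqrt p\,m_k(a\sqrt p)$. Its hypothesis is the equation defining $m_k$, and $\delta\geq c$. Let $R\subseteq R'$ be the rectangles in either half of the stage. It is enough to show that $\Prob(D(R,R'))$ is at least half of the total weight of the growth sequences from $R$ to~$R'$.

Fix $a$ rows and $a$ columns of $R$, and call a site \emph{central} if it lies in one of them. We \emph{mark} a growth sequence by choosing one of the $a$ central sites of the new line at each side move, and a block of the given order at each corner move. Let $\Omega$ be the set of all chosen sites. Each row and column of $R'$ that misses $R$ contains exactly one site of~$\Omega$. The event $A\cap(R'\setminus R)=\Omega$ implies $D(R,R')$. Its probability is at least $p^{|\Omega|}/2$, because $p|R'\setminus R|=o(1)$. The sum of $p^{|\Omega|}$ over all markings is the weight of the sequence.

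It remains to show that these events are disjoint, that is, that $\Omega$ determines the marked sequence. Suppose that we have recovered the sequence up to some state, and consider an open corner. We claim that the next move is a corner move there if and only if the two lines containing the sides at this corner each have a site of $\Omega$ in the quadrant beyond the corner.

This condition is clearly necessary. If it holds, consider the first later move that advances either of these two sides. That move chooses a site in the quadrant, so it advances both sides and is a corner move at this corner. Every move other than a pause advances the active side, so the next move is either this one or a pause. After a pause, both sides would be blocked, and no move advances two blocked sides. This proves the claim.

In this case, the order of the move is the least $l$ such that the $l\times l$ square at the corner contains $l$ sites of $\Omega$, and the block is then determined. If the next move is not a corner move, then it is a side move exactly when the active side contains a central site of~$\Omega$. Indeed, after a pause this side can be advanced only by a corner move, and blocks contain no central sites.
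\end{proof}

\begin{lemma}\label{le:large}
Let $p^{-1/2}\leq n=2a\leq N/2$ and $M=\lceil n^{2/3}\rceil$. There exists $a'\in[a+M,a+M+2]$ such that
\[
I(a',a')\geq p^C\,I(a,a)\prod_{l=2a+1}^{2a'}\rho_l\Bigl(1+\frac{\kappa\sqrt p\,e_l}{\rho_l}\Bigr)^{1-p^{1/7}}.
\]
\end{lemma}

\begin{proof}
Here we let $A$ choose the moves. In each state, reveal the corner sites at the open corners. If exactly one is infected, make the corner move of order $1$ there. If none is, reveal the active side, and make a side move if it is occupied and a pause if it is empty. Stop if two infected corner sites are found, or if a pause is required when $j=3$.

By induction, every site revealed so far lies in the current rectangle, in a blocked side, or at a sealed corner. Hence each move is decided by sites not yet revealed, and the probability of following a given growth sequence is the product of the probabilities of its moves. Distinct growth sequences from $R$ to $R'$ give disjoint events, each of which implies $D(R,R')$.

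Let $F_0(a_1,b_1)=B(a_1,b_1)\rho_1\cdots\rho_{a_1+b_1}$. Multiply the probability of each move by the ratio of the values of $F_0$ before and after it. During the stage, the dimensions $(a_1,b_1)$ of the rectangle are $a+O(M)$. Write $n_1=a_1+b_1$. By~\eqref{eq:Delta}, a horizontal side move receives weight at least
\[
(1-p)^2\frac{\rho(b_1)\rho(a_1+1)}{\rho_{n_1+1}\rho_{n_1+2}}\geq1-O\Bigl(p+\frac{M^2}{n^2}+\frac1n\Bigr)\geq1-\frac CM,
\]
and the same holds for a vertical one. So the side moves together contribute at least a constant factor. Since $M/n$ and $qM$ are $O(p^{1/6})$, a corner move receives weight at least
\[
p(1-p)\frac{\rho(a_1+1)\rho(b_1+1)}{\rho_{n_1+1}\rho_{n_1+2}^2\rho_{n_1+3}}\geq\bigl(1-p^{1/7}\bigr)\frac{p}{\rho_n^2}=:w_1.
\]
A pause has probability at least $(1-p)^2e^{-q(a+O(M))}\geq(1-p^{1/7})e_n^2=:\theta$.

Apply Lemma~\ref{le:frozen} with $k=1$, $\sigma=1$, and
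\[
z=1+\bigl(1-p^{1/7}\bigr)\kappa\sqrt p\,e_n/\rho_n.
\]
Both $\delta$ and $\theta$ lie in $[p^C,1]$, so we obtain
\[
\frac{I(a',a')}{I(a,a)}\geq p^Cz^{2(a'-a)}\frac{F_0(a',a')}{F_0(a,a)}.
\]
The result follows from Lemma~\ref{le:B}(iii), Bernoulli's inequality, and the fact that $e_l/\rho_l$ is decreasing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:droplet}(i)]
Fix $k$ and $X\geq1$. Starting from $I(1,1)=p$, apply Lemma~\ref{le:small} until the side length exceeds $X/\sqrt p$. Then apply Lemma~\ref{le:large} until it reaches some $a_*\in[N/4,N/3]$. There are $O(p^{-2/5})$ stages in all, so the factors $p^C$ contribute $o(p^{-1/2})$ to the logarithm.

In the first phase, $m_k$ changes by $O(p^{2/5})$ during a stage, and $\rho_l=(1+O(\sqrt p))\,pl/2$. Hence this phase contributes
\[
\sum_{l\leq2X/\sqrt p}\log\rho_l+\frac2{\sqrt p}\int_0^X\log\frac{m_k(x)}x\,dx+o(p^{-1/2}).
\]
In the second phase, the exponent $1-p^{1/7}$ costs only $O(p^{1/7}L/\sqrt p)$. Therefore
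\[
\log I(a_*,a_*)\geq\Sigma(X,2a_*)-\frac2{\sqrt p}\int_0^X\log\frac{m(x)}{m_k(x)}\,dx-o(p^{-1/2}).
\]
Let $k\to\infty$ and then $X\to\infty$, and use Proposition~\ref{prop:sums}. Larger squares are covered because $I(a+1,a+1)\geq\rho(a)^2I(a,a)$ and $\prod_{a\geq N/4}\rho(a)^2\geq1/2$. With $k=1$, every move absorbs a single infected site, and we obtain the bound for the local model.
\end{proof}

\section{Proof of Theorem~\ref{thm:droplet}(ii) and (iii)}\label{se:upper}

Let $F(a,b)=B(a,b)G(a+b)$, and write $F(R)$ for $F(\dim R)$. Our aim is the following bound.

\begin{proposition}\label{prop:upper}
If $a+b\leq N$, then $I(a,b)\leq p^{-5}F(a,b)$.
\end{proposition}

We will use blocks of order at most $k_0=\lceil L^4\rceil$, and we call a rectangle \emph{small} if $\phi\leq k_1:=\eta^2/\sqrt p$. The first two lemmas will control mergers with small and with large rectangles.

\begin{lemma}\label{le:count}
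Let $K\geq1$ and $y,\xi>0$ satisfy $y+3K\xi\leq y_c$. Then
\[
\sum_\Omega y^{|\Omega|}\xi^{\ex(\Omega)}\leq1,
\]
where the sum is over assembled sets with $\phi([\Omega])\leq K$, up to translation.
\end{lemma}

\begin{proof}
Consider the terms with $|\Omega|\leq l$. Let $V_l$ be the sum over those sets that are a corner-to-corner join along the main diagonal, and let $U_l$ be the sum over the rest. In a join of the first kind, we may take the lower part to be minimal, and then it is not itself such a join. Hence $V_{l+1}\leq U_l(U_l+V_l)$.

Any other set is a single site, a corner-to-corner join along the other diagonal, or a join in which the two closures share a row or column. In each coordinate, two touching rectangles have two relative positions without overlap and at most $2K$ with overlap. So the joins of the last kind contribute a factor of at most $(2+2K\xi)^2-4\leq12K\xi$, and
\[
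U_{l+1}\leq y+V_{l+1}+12K\xi(U_l+V_l)^2.
\]
The numbers $U=1-1/\sqrt2$ and $V=3/\sqrt2-2$ satisfy $U+V=\sqrt2-1$, $V=U(U+V)$, and $U-V=y_c$. Since $12(U+V)^2<3$, induction gives $U_l\leq U$ and $V_l\leq V$.
\end{proof}

\begin{lemma}\label{le:merge}
If $k_1<a'+b'\leq a+b\leq N$, $0\leq s\leq a'$, and $0\leq t\leq b'$, then
\[
F(a,b)F(a',b')\leq\exp\bigl(-p^{-1/3}\bigr)F(a+s,b+t).
\]
\end{lemma}

Lemma~\ref{le:merge} is proved in the Appendix. We also need to know that $\mu_n$ is nearly increasing. Let $\bar\mu_n=\mu_n-5p$ and $\mu_*=\sqrt p\,(z_c+\eta/2)$.

\begin{lemma}\label{le:mu}
For $l\geq n\geq0$, we have $\mu_l\geq\bar\mu_n\geq\mu_*$. Moreover,
\[
\Phi\bigl(\bar\mu_n/\sqrt p\bigr)\leq\beta(x_n)+O(\sqrt p).
\]
\end{lemma}

\begin{proof}
Let $u=e_n-e_l$. Since $\beta$ is $1$-Lipschitz,
\[
\mu_l-\mu_n\geq(\rho_l-\rho_n)(1-e_l)-3\sqrt p\,u=u(e_n+e_l)(1-e_l)-3\sqrt p\,u.
\]
The factors $e_n+e_l$ and $1-e_l$ are both at least $u$, and their sum is at least~$1$. So $\mu_l-\mu_n\geq u^2/2-3\sqrt p\,u\geq-5p$. As $\mu_0=\sqrt p\,(z_c+\eta)$, we also get $\bar\mu_n\geq\mu_*$.

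Next, $1-e_n\leq\rho_n=x_n\sqrt p$, so $\bar\mu_n/\sqrt p\geq m(x_n)+\eta-(3x_n+5)\sqrt p$. If $x_n\leq p^{-1/4}$, this is at least $m(x_n)$, and we are done. Otherwise $\bar\mu_n/\sqrt p\geq p^{-1/4}$, and $\Phi(\bar\mu_n/\sqrt p)=\kappa+O(\sqrt p)$.
\end{proof}

By Lemmas \ref{le:B} and~\ref{le:mu}, if $\phi(R)=n$ and $\dim R'=\dim R+(s,t)$, then
\begin{equation}\label{eq:Fratio}
F(R)/F(R')\leq2^{|s-t|}\,\bar\mu_n^{-(s+t)}.
\end{equation}

Now we define the exploration. Fix a rectangle $T$, and ignore all infected sites outside it. A corner is \emph{live} if $A$ contains a block of order at most $k_0$ at that corner. A state is \emph{valid} if its blocked sides are empty and none of its sealed corners is live. We start from a single infected site with $j=0$. In a valid state $(R,i,j)$ with $R\neq T$, we proceed as follows, breaking ties by a fixed rule.
\begin{enumerate}[(E1)]
\item If no open corner is live and the active side is occupied, make a side move.
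\item If no open corner is live, the active side is empty, and $j\leq2$, pause.
\item If an open corner is live, choose a block there, of order $k$ say, and make the corner move. If the new state is valid, call the move \emph{regular}. Otherwise, one of the at most $2k$ sites just added to the remaining blocked sides is infected. Advance that side by one line as well, and call the combined move \emph{irregular}. If $k\geq2$, continue with $j=0$. If $k=1$, continue with only side $i+2$ blocked.
\item If no open corner is live, the active side is empty, and $j=3$, look for an assembled set $\Omega\subseteq A\setminus R$ such that $S=[\Omega]$ touches $R$ and $\phi(S)\leq\phi(R)$. If there is one, continue from $[R\cup S]$ with $j=0$, and call this a \emph{merger}. If not, stop.
\end{enumerate}

These rules preserve validity. In (E1), the blocked sides gain only corner sites of open corners, which are uninfected. In (E2), any newly sealed corner was open and not live. In an irregular move with $k=1$, the extra infected site is a corner site of $R$, and its corner cannot be sealed. So $j=3$ and both open corner sites are infected. Sides $i-1$, $i$, and $i+1$ then advance, while side $i+2$ gains the two sealed corner sites and remains empty.

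\begin{lemma}\label{le:reach}
If $T$ is internally filled, then the exploration from some site of $A\cap T$ reaches~$T$.
\end{lemma}

\begin{proof}
Start from the site $T_0$ of Lemma~\ref{le:rect}, and suppose that the exploration stops at $R\neq T$. Take the largest $l$ with $T_l\subseteq R$. Then $S_l$ touches $R$ but is not contained in it. Let $A'=(A\cap S_l)\setminus R$. If no rectangle of $[A']$ touched $R$, then $R\cup[A']$ would be its own closure, and so would contain $S_l$. As $S_l$ is connected and touches $R$, this would force $S_l\subseteq R$. Hence some rectangle $S$ of $[A']$ touches $R$, and $\phi(S)\leq\phi(S_l)\leq\phi(T_l)\leq\phi(R)$. So a merger was available, a contradiction.
\end{proof}

\begin{lemma}\label{le:geometry}
In a merger, let $\dim[R\cup S]=\dim R+(s,t)$ and $r=\phi(S)-s-t$. Then $s,t\geq2$, $S$ contains a corner site of $R$, and $|s-t|\leq\ex(\Omega)+r$. If $|\Omega|\leq k_0$, then $\ex(\Omega)+r\geq1$.
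\end{lemma}

\begin{proof}
Let $R^+$ be $R$ together with its sides and corner sites. In (E4), all four sides are empty and no corner is live, so $\Omega\cap R^+=\emptyset$. Some column of $S$ meets $R^+$, and this column contains a site of $\Omega$, which must lie above or below $R^+$. Hence $t\geq2$, and likewise $s\geq2$. So $S$ meets $R^+$ and extends beyond it in both coordinates, which means that it contains a corner site.

If $\dim S=(a',b')$, then $s\leq a'$ and $t\leq b'$, so $|s-t|\leq|a'-b'|+r\leq\ex(\Omega)+r$. Finally, if $\ex(\Omega)=r=0$, then $\Omega$ is a separable permutation matrix placed at a corner of~$R$. Its first indecomposable part is a block that is not of order at most $k_0$, so $|\Omega|>k_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
We use induction on $\phi(T)$. The case of a single site follows from $F(1,1)\geq p$.

To each possible step of the exploration, from $R$ to $R'\subseteq T$, we attach an event that the step implies.
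\begin{itemize}
\item For a side move, the active side is occupied.
\item For a regular corner move, the chosen block is infected and the released side of $R$ is empty.
\item For an irregular move, the chosen block and the chosen extra site are infected.
\item For a merger with $S$ small, the chosen set $\Omega$ is infected.
\item For any other merger, $[(A\cap S)\setminus R]=S$. This has probability at most $p^{-5}F(S)$ by induction.
\item For a pause, we take the sure event.
\end{itemize}
Each event depends only on the sites of $R'\setminus R$. So along any sequence of steps the events are independent. The \emph{weight} of a step is the probability of its event multiplied by $F(R)/F(R')$. Let
\[
\delta_n=\frac{\sqrt p\,(\beta(x_n)e_n+\eta/2)}{\mu_n},\qquad\psi_j(n)=v_j\delta_n^j.
\]
Then $\delta_n$ is decreasing in $n$, it is at most $1$, and
\begin{equation}\label{eq:delta}
\frac{\eta\sqrt p}{2\mu_n}\leq\delta_n\leq\frac{3\sqrt p}{\mu_n}.
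\end{equation}

\begin{claim}\label{cl:drift}
For each state $(R,i,j)$ with $\phi(R)=n$, the sum over all steps to a state $(R',i',j')$ of the weight times $\psi_{j'}(\phi(R'))$ is at most $\psi_j(n)$.
\end{claim}

Assume the claim. Iterating it shows that the sequences of steps from a given site to $T$ have total weight at most $1/\min\psi\leq p^{-2}$. By Lemma~\ref{le:reach} and a union bound, the probability that $T$ is internally filled is at most
\[
|T|\,p\cdot p^{-2}\,\frac{F(T)}{F(1,1)}\leq p^{-5}F(T),
\]
which completes the induction.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:drift}]
Let $\dim R=(a,b)$. We drop the index $n$ from $\mu$, $\bar\mu$, $\delta$, and~$\psi_j$. Since $\delta_n$ is decreasing, we may evaluate every $\psi_{j'}$ at~$n$.

First we show that side moves, pauses, and regular corner moves contribute at most
\begin{equation}\label{eq:regular}
(1-\eta\delta/9)\,\psi_j.
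\end{equation}
By symmetry, assume that a side move would add a column. Its weight is
\[
\sigma=\frac{\rho(b)\rho(a+1)}{\rho_{n+2}\,\mu_{n+1}}.
\]
By~\eqref{eq:Fratio}, the regular moves at one open corner have total weight at most $w=e^{-q\min\{a,b\}}W(p/\bar\mu^2)$. So we must bound $\sigma\psi_j+\psi_{j+1}+o_jw\psi_{j-1}$.

Suppose that $\Delta(a,b)\leq\eta^4$. By \eqref{eq:Delta}, \eqref{eq:delta}, and Lemma~\ref{le:mu},
\[
\sigma\leq\frac{\rho_{n+1}}{\mu_{n+1}}\leq\frac{\rho_n+6p}{\mu}=1-\delta-\frac{\eta\sqrt p/2-6p}{\mu}\leq1-\delta-\frac{\eta\delta}9.
\]
Since $e_n$ lies between $e^{-qa/2}$ and $e^{-qb/2}$, we have $e^{-q\min\{a,b\}/2}\leq e_n+\eta^2$. Hence, by Lemma~\ref{le:mu},
\[
\kappa\sqrt w\leq(e_n+\eta^2)\frac{\sqrt p}{\bar\mu}\,\Phi\Bigl(\frac{\bar\mu}{\sqrt p}\Bigr)\leq\frac{\sqrt p}{\mu}\bigl(\beta(x_n)e_n+O(\eta^2)\bigr)\leq\delta.
\]
Now \eqref{eq:eigen} gives $\psi_{j+1}+o_jw\psi_{j-1}\leq\delta\psi_j$, and \eqref{eq:regular} follows.

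Suppose instead that $\Delta(a,b)>\eta^4$. Then
\[
\sigma\leq(\rho_n^2-\Delta+q)/\rho_n^2\leq1-\eta^4/2.
\]
Also $\mu\geq\rho_n\geq\eta^2$, so that $\eta\sqrt p/4\leq\delta\leq3\sqrt p/\eta^2$ and $w=O(p/\eta^4)$. Thus $\psi_{j+1}+o_jw\psi_{j-1}=O(\sqrt p/\eta^5)\psi_j$, and \eqref{eq:regular} holds again.

Since $\psi_j\geq v_3\delta^3$, it remains to show that irregular moves and mergers contribute $O(p^{1/5})\delta^4$. We use $\sqrt p/\bar\mu=O(\delta/\eta)$, which follows from~\eqref{eq:delta}. The irregular moves with $k=1$ lead to $j'=1$, so by~\eqref{eq:Fratio} they contribute
\[
O\bigl(p^2\bar\mu^{-3}\delta\bigr)=O\bigl(\sqrt p\,\eta^{-3}\bigr)\delta^4.
\]
Those with $k\geq2$ contribute at most
\[
\frac{8k_0p}{\bar\mu}\sum_{k\geq2}W_k\Bigl(\frac p{\bar\mu^2}\Bigr)^k=O(k_0\sqrt p)\Bigl(\frac p{\bar\mu^2}\Bigr)^2=O\bigl(k_0\sqrt p\,\eta^{-4}\bigr)\delta^4.
\]
By Lemmas \ref{le:merge} and~\ref{le:geometry}, the mergers in which $S$ is not small contribute at most $N^4p^{-5}\exp(-p^{-1/3})$, which is negligible.

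Finally, consider a merger with $S$ small. Put $y_*=p/\mu_*^2$, and note that $y_c-y_*\geq c\eta$. We have $4\leq s+t=2|\Omega|-\ex(\Omega)-r$. So by \eqref{eq:Fratio} and Lemma~\ref{le:geometry}, the weight of the merger is at most
\[
\Bigl(\frac{\mu_*}{\bar\mu}\Bigr)^4p^{|\Omega|}\,2^{|s-t|}\mu_*^{-(s+t)}\leq C\eta^{-4}\delta^4\,y_*^{|\Omega|}\bigl(5\sqrt p\bigr)^{\ex(\Omega)+r}.
\]
Given $\Omega$ up to translation, there are at most $\phi(S)^2$ positions in which $S$ contains a corner site. For the sets with $|\Omega|\leq k_0$, we have $\ex(\Omega)+r\geq1$. Applying Lemma~\ref{le:count} with $K=2k_0$, $y=y_*$, and $\xi=p^{1/4}$ shows that these sets contribute $O(\eta^{-4}k_0^2p^{1/4})\delta^4$. For the sets with $|\Omega|>k_0$, we apply it with $K=k_1$, $y=(y_*+y_c)/2$, and $\xi=5\sqrt p$. These sets contribute at most
\[
C\eta^{-4}k_1^2(1-c\eta)^{k_0}\delta^4\leq p\,\delta^4.\qedhere
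\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:droplet}(ii) and (iii)]
By Proposition~\ref{prop:upper} and Lemma~\ref{le:B}(iii), we have $I(a,b)\leq p^{-7}G(a+b)$. So (ii) follows from Proposition~\ref{prop:sums}.

For (iii), the terms with $a+b\leq100$ sum to $O(p)$. We have $\mu_l\leq p^{1/3}$ for $l\leq100$, $\mu_l\leq1/2$ for $l\leq1/p$, and $\mu_l\leq1+3\sqrt p$ for all~$l$. Hence $G(n)\leq p^{33}$ for $100\leq n\leq N$, which disposes of the other terms.

For the local model, take $k_0=1$ and omit mergers. If the exploration from the initial site of a local filling reaches (E4), then no infected site outside $R$ touches $R$, so the filling cannot leave~$R$. Thus Lemma~\ref{le:reach} still holds. The rest of the proof applies with $W(y)=y$, $\Phi=\beta=\kappa$, and $\kappa$ in place of~$z_c$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and~\ref{thm:local}}\label{se:proofs}

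For $\varepsilon>0$, let $n_d^\pm(\varepsilon)=\exp_{(d-1)}(\Lambda\pm\varepsilon/\sqrt p)$. We prove two lemmas by induction on~$d$. Both are quantitative versions of arguments in~\cite{HolD}.

\begin{lemma}\label{le:plus}
Fix $d\geq2$ and $\varepsilon,K>0$. If $p$ is sufficiently small, then $1-P_d(n)\leq n^{-K}$ for all $n\geq n_d^+(\varepsilon)$.
\end{lemma}

\begin{proof}
Let $d=2$ and $t=\lceil(K+4)(\log n)/p\rceil\geq N$. The square $[n]^2$ is internally filled if it contains an internally filled $t\times t$ square and every horizontal or vertical segment of length $t$ in it is occupied. By Theorem~\ref{thm:droplet}(i), this fails with probability at most
\[
\exp\bigl(-\lfloor n/t\rfloor^2e^{-2\Lambda-\varepsilon/\sqrt p}\bigr)+2n^2e^{-pt}\leq n^{-K}.
\]

Now let $d\geq3$. The set $[t+1]^d\setminus[t]^d$ is a disjoint union of faces, of which $\binom df$ are $f$-dimensional cubes of side $t$, for $0\leq f<d$. Suppose that $[t]^d$ is infected and that each face with $f\geq1$ is internally filled under the $f$-dimensional rule. Then the faces become infected in order of decreasing dimension. Hence
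\begin{equation}\label{eq:faces}
P_d(t+1)\geq P_d(t)\prod_{f=1}^{d-1}P_f(t)^{\binom df},
\end{equation}
and the same holds in every dimension. Since $\prod_tP_1(t)=\prod_t\rho(t)\geq e^{-C/p}$, it follows that $P_f(t)\geq\exp(-Ct^{f-2}/p)$ for $2\leq f\leq d$. Let $t_0=n_{d-1}^+(\varepsilon/2)$. By \eqref{eq:faces} and the induction hypothesis,
\[
\inf_tP_d(t)\geq\exp\bigl(-Ct_0^{d-2}/p\bigr)\geq n_d^+(\varepsilon)^{-1/2}.
\]

The cube $[n]^d$ contains at least $n$ disjoint cubes of side $\lfloor\sqrt n\rfloor\geq t_0$. With probability at least $1-e^{-\sqrt n}$, one of them is internally filled. It then grows to fill $[n]^d$, provided that every cube in $[n]^d$ of dimension between $1$ and $d-1$ and side at least $\lfloor\sqrt n\rfloor$ is internally filled under the rule of its own dimension. There are at most $2^dn^{d+1}$ such cubes, so the induction hypothesis, applied with a larger $K$, finishes the proof.
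\end{proof}

Call a connected subset of $\Z^d$ \emph{spanned} if its sites can be ordered so that each one either lies in $A$ or has an earlier neighbor in every coordinate direction. Its \emph{length} is the longest side of its bounding box. Every component of the closure of a finite subset of $A$ is spanned. As observed in~\cite{AL}, a spanned set of length at least $k$ contains one with length in $[k,2k)$. To see this, add its sites in order, and stop when a component of length at least $k$ first appears. Let $f_d(t)$ be the probability that the origin lies in a spanned set of length~$t$.

We will use the van den Berg--Kesten inequality~\cite{BK}: the probability that several increasing events occur on disjoint sets of sites is at most the product of their probabilities.

\begin{lemma}\label{le:minus}
Fix $d\geq2$ and $\varepsilon>0$, and let $n_d=n_d^-(\varepsilon)$. There is an integer $K_d=K_d(p)$ such that as $p\to0$,
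\begin{equation}\label{eq:minus}
\sum_{t<K_d}(2t+1)^df_d(t)\to0\qquad\text{and}\qquad n_d^d\log n_d\sum_{K_d\leq t<2K_d}f_d(t)\to0.
\end{equation}
Consequently, $P_d(n)\to0$ uniformly for $n\leq n_d$.
\end{lemma}

\begin{proof}
The last statement follows from the first sum if $n<K_d$, and from the second sum otherwise.

Let $d=2$ and $K_2=\lceil N/2\rceil$. The bounding box of a spanned set is internally filled, so the first sum tends to $0$ by Theorem~\ref{thm:droplet}(iii). If $t\geq K_2$, then this box contains an internally filled rectangle with $N/2\leq\phi\leq N$. So the second limit follows from Theorem~\ref{thm:droplet}(ii).

Let $d\geq3$, and apply the induction hypothesis with $\varepsilon/2$. Write $n'=n_{d-1}^-(\varepsilon/2)$, and let $\chi=o(1)$ be the first sum in \eqref{eq:minus} for dimension $d-1$. Let $Q$ be a cube of side $t\leq n'$, and cut it into $t$ slices perpendicular to a given axis. Let $Z$ be the union of the $(d-1)$-dimensional closures of the infected sites in the individual slices. Then $Z$ is closed under the $d$-dimensional rule, so $[A\cap Q]\subseteq Z$.

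Put $h=\lceil d\log(t+1)\rceil$. We claim that $Z$ contains a path across a given slab of $h$ consecutive slices with probability at most $1/2$. By the second limit in \eqref{eq:minus}, the probability that one of these slices contains a component of length at least $K_{d-1}$ is $o(1)$. If none does, then a crossing yields a sequence of $l\geq h$ distinct components of the slices, each adjacent to the next. These are disjoint spanned sets of length less than $K_{d-1}$. Sum over the sites at which the path enters and leaves each component. By the van den Berg--Kesten inequality, such a sequence exists with probability at most
\[
t^{d-1}\sum_{l\geq h}(2\chi)^l\leq2t^{d-1}e^{-2h}\leq1/8.
\]
This proves the claim.

A spanned set of length $t$ that contains the origin crosses one of $t^d$ cubes of side $t$ in one of $d$ directions. Disjoint slabs are independent, so
\[
f_d(t)\leq dt^d\,2^{-\lfloor t/\lceil d\log(t+1)\rceil\rfloor}\qquad\text{for }t\leq n'.
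\]
Take $K_d=\lfloor n'/2\rfloor$. Since we also have $f_d(t)\leq(2t+1)^dp$, the first limit in \eqref{eq:minus} follows by dominated convergence. The second follows because $\log n_d=o(n'/\log n')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $p_\pm$ be the right-hand side of \eqref{eq:main} with $\mp2\varepsilon$ in place of $o(1)$. Substituting into \eqref{eq:Lambda} gives
\[
\Lambda(p_\pm)=\ell\mp(2\varepsilon+o(1))/\sqrt{p_\pm}.
\]
So by Lemmas \ref{le:plus} and~\ref{le:minus}, $P_d(n)$ tends to $1$ at $p_+$ and to $0$ at $p_-$. Since $P_d(n)$ is increasing in $p$, this proves~\eqref{eq:main}.

Now let $d=2$ and $n=n_2^+(\varepsilon)$. By the proof of Lemma~\ref{le:plus}, with high probability a given $n\times n$ box containing the origin has an internally filled square of side $t=O(p^{-2})$, and all segments of length $t$ in the box are occupied. This square is infected by time $t^2$. An infected $t\times t$ square infects each adjacent segment of length $t$ within $t$ steps, so $\tau\leq t^2+2nt$.

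Conversely, if $\tau\leq n:=n_2^-(\varepsilon)$, then the origin lies in an internally filled rectangle contained in $[-n,n]^2$. Either this rectangle has $\phi\leq N$, or it contains an internally filled rectangle with $N/2\leq\phi\leq N$. By Theorem~\ref{thm:droplet}(iii) and~(ii), each of these events has probability $o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
The growth used for $d=2$ in Lemma~\ref{le:plus} is local, and a locally filled rectangle with $\phi\geq N/2$ contains one with $N/2\leq\phi\leq N$. So the first statement follows from the local form of Theorem~\ref{thm:droplet}, exactly as above. For the second, parts (i) and (ii) of that theorem both apply to a square of side $\lfloor N/2\rfloor$.
\end{proof}

\section{Open Questions}\label{se:open}

Our proof gives no useful rate for the error term in Theorem~\ref{thm:main}. The upper bound on $I(a,b)$ loses a term of order $p^{-1/2}/L$ in the exponent through the choice of $\eta$, and the lower bound uses blocks of bounded order. Neither loss appears to be essential, and the numerical data in~\cite{HTnum} for the local model suggest that the next term is smaller by a power of~$p$.

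\begin{conjecture}
There exists $c>0$ such that for all $d\geq2$, the term $o(1)$ in \eqref{eq:main} is $O(\ell^{-c})$.
\end{conjecture}

It would also be interesting to know which planar update rules are local in the strong sense of~\cite{HT}. For the modified rule, locality fails because, at the scale $p^{-1/2}$, a cluster that fills itself supplies new lines as cheaply as isolated sites do.

\appendix
\section{}\label{appendix}

This appendix contains the two calculations postponed above.

\begin{proof}[Proof of Proposition~\ref{prop:sums}]
We evaluate the three parts of $\Sigma(X,n)$ in turn. Since $\int_0^\infty\log(1-e^{-z})\,dz=-\lambda$, comparison with an integral gives
\begin{equation}\label{eq:part1}
\sum_{l\leq n}\log\rho_l=-\frac{2\lambda}p+O(L).
\end{equation}

Next, $e_l/\rho_l=1/(2\sinh(ql/4))\leq2/(ql)$, and
\[
\int_{l_0}^\infty\frac{dl}{2\sinh(ql/4)}=\frac2q\log\coth\frac{ql_0}8.
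\]
Take $l_0=2X/\sqrt p$ and use $\log(1+u)=u+O(u^2)$. The terms with $l>n\geq N/2$ are negligible, so the last sum in $\Sigma(X,n)$ equals
\begin{equation}\label{eq:part3}
\frac2{\sqrt p}\Bigl(\frac{\kappa L}2-\kappa\log\frac X4+O(1/X)+o(1)\Bigr),
\end{equation}
where the constant in $O(1/X)$ is absolute.

For the integral, write $W=W(m(x)^{-2})$, $\theta=1-x/m(x)$, and $u=\beta(x)/\kappa$. By \eqref{eq:m} and the equation $W=y+W^2/(1-W)$,
\[
\theta^2=\kappa^2W,\qquad m\theta=\kappa u,\qquad W=\frac{u^2-1}{2u^2-1}.
\]
At $x=0$ we have $u=\kappa/\sqrt2$, and $u-1\sim1/(2x^2)$ as $x\to\infty$. Also,
\[
m\,d\theta=\frac\kappa2\,u\,\frac{dW}W=\kappa\Bigl(\frac1{u^2-1}-\frac1{2u^2-1}\Bigr)du.
\]
Integrating by parts, we find that as $X\to\infty$,
\begin{align}
\int_0^X\log\frac{m(x)}x\,dx&=X\log\frac{m(X)}X+\int_{\theta(X)}^1m\,d\theta\notag\\
&=\kappa+o(1)+\frac\kappa2\biggl[\log\frac{u-1}{u+1}-\frac1{\sqrt2}\log\frac{\sqrt2u-1}{\sqrt2u+1}\biggr]_{u(X)}^{\kappa/\sqrt2}\notag\\
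&=\kappa\log\frac X4+\nu+o(1).\label{eq:part2}
\end{align}
The last step uses $\kappa^2-2=\sqrt2$, $\kappa^2-1=1+\sqrt2$, and~\eqref{eq:nu}. If $m(x)=x+\kappa$, then the integral is $\kappa\log(X/4)+\nu_{\loc}+o(1)$. Combining \eqref{eq:part1}, \eqref{eq:part3}, and~\eqref{eq:part2} proves the statement about~$\Sigma$.

It remains to compare $\log G(n)$ with $\Sigma(X,n)$. We have
\[
x_l\geq c\min\{l\sqrt p,\,p^{-1/2}\}\qquad\text{and}\qquad\mu_l-\eta\sqrt p\geq c\sqrt p\,(1+x_l).
\]
So deleting $\eta$ from \eqref{eq:mu} changes $\log G(n)$ by at most $C\eta\sum_{l\leq n}(1+x_l)^{-1}=O(\eta L/\sqrt p)$. After this change, the terms $\log(\mu_l/\rho_l)$ with $l\leq l_0$ form a Riemann sum, which equals the integral term of $\Sigma(X,n)$ up to $o(p^{-1/2})$. For $l>l_0$, replacing $\beta(x_l)$ by $\kappa$ costs $O(\sum_{l_0<l\leq n}x_l^{-3})=O(X^{-2}p^{-1/2})$. Letting $X\to\infty$ completes the proof.
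\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:merge}]
Let $n=a+b$, $k=a'+b'$, and $r=k-s-t$.

First suppose that $n\leq p^{-3/5}$. Since $\rho(u)=qu\,e^{O(qu)}$, we have
\[
B(a,b)=2^{-n}\binom na\exp\bigl(O(p^{-1/5})\bigr),
\]
and similarly for the other two rectangles. The inequality $\binom{n+s+t}{a+s}\geq\binom na\binom{s+t}s$ then gives
\[
\frac{B(a,b)B(a',b')}{B(a+s,b+t)}\leq\frac{k^r}{(a'-s)!\,(b'-t)!}\exp\bigl(O(p^{-1/5})\bigr).
\]
For $l\leq2n$, we have $\mu_l=\sqrt p\,\bigl(m(l\sqrt p/2)+\eta+O(p^{3/10})\bigr)\leq Cp^{2/5}$. Hence
\[
\frac{G(n)G(k)}{G(n+k-r)}\leq\bigl(Cp^{2/5}\bigr)^r\exp\bigl(O(p^{-3/10})\bigr)\prod_{l\leq k}\frac{m(l\sqrt p/2)+\eta}{m((n+l)\sqrt p/2)+\eta}.
\]
As $r=(a'-s)+(b'-t)$, the factors involving $r$ in these two bounds multiply to at most $\exp(2Ckp^{2/5})=\exp(O(p^{-1/5}))$. Since $l\leq n$ and $n\sqrt p\geq\eta^2$, \eqref{eq:mgrowth} shows that each factor in the last product is at most $1-c\eta^4$. So the ratio in question is at most
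\[
\exp\bigl(-c\eta^6p^{-1/2}+O(p^{-3/10})\bigr)\leq\exp\bigl(-p^{-1/3}\bigr).
\]

Now suppose that $n>p^{-3/5}$, and put $\zeta=e^{-q/2}$, so that $\rho_l=1-\zeta^l$. By Lemma~\ref{le:B} and the bounds $\rho_l\leq\mu_l\leq\rho_l+3\sqrt p$,
\[
\frac{F(a,b)}{F(a+s,b+t)}\leq\prod_{l\leq k}\frac{1+\zeta^{n+l}}{1-\zeta^{n+l}}\qquad\text{and}\qquad F(a',b')\leq(k+1)\prod_{l\leq k}\bigl(1-\zeta^l+3\sqrt p\bigr).
\]
Since $1-\zeta^n\geq cp^{2/5}$, the product of these two bounds is at most
\[
(k+1)\prod_{l\leq k}\bigl(g_l+Cp^{1/10}\bigr),\qquad\text{where}\qquad g_l=\frac{(1-\zeta^l)(1+\zeta^{n+l})}{1-\zeta^{n+l}}.
\]
As $n\geq l$, we have $g_l\leq(1+\zeta^{2l})/(1+\zeta^l)\leq1$. If $l\leq\min\{k/4,1/q\}$, then $n+l\geq5l$ and $\zeta^l\geq e^{-1/2}$, so
\[
g_l\leq\frac2{1+\zeta^l+\dots+\zeta^{4l}}<\frac9{10}.
\]
Therefore the ratio in question is at most
\[
(k+1)\exp\bigl(-c\min\{k,1/p\}+Ckp^{1/10}\bigr).
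\]
This is less than $\exp(-p^{-1/3})$, because $k_1<k\leq N$.
\end{proof}

\end{document}
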